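\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\dfz}{\triangleq}

\begin{document}

\title{Fractional Clique Decompositions of Random Hypergraphs: Sharp Threshold through Degree Concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This work determines when the edges of a random graph or hypergraph can be {\em fractionally decomposed} into cliques, that is, when the cliques can be given nonnegative weights that add up to one on every edge. An edge contained in no clique makes this impossible. We prove that, for every uniformity $k\geq 2$ and every clique size $r>k$, there is no other obstruction: with high probability, at all stages of the random $k$-graph process simultaneously, a fractional decomposition exists if and only if every edge lies in a clique. This gives $i)$ the sharp threshold, which for triangles has the conjectured value $\sqrt{3\log n/(2n)}$; and $ii)$ the limiting probability inside the critical window. The same method gives the sharp threshold for fractional Steiner systems in a random hypergraph. The best bound known to us located the clique threshold within a factor $n^{o(1)}$. Our approach parallels a principle from graph learning under partial observability: when degrees {\em concentrate}, the influence of the unobserved part of a system reduces to a harmless {\em bias}, and a {\em gap} emerges. We prove a deterministic criterion under which an approximate decomposition can be made exact, however sparse the hypergraph is.
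\end{abstract}

\section{Introduction}
\IEEEPARstart{P}{artitioning} the edges of a graph or hypergraph into cliques is the basic problem of design theory. Its linear relaxation, in which cliques may be used with fractional weights, is a standard first step toward an actual partition. The relaxation is free of divisibility constraints, but it is a system of equations with no slack, and it becomes hard to solve when each edge lies in few cliques.

Random graphs are the natural test case, and the question of when they admit a fractional triangle decomposition goes back to Yuster~\cite{Yuster}. Edges that lie in no triangle disappear from $\mathscr{G}(n,p)$ at $p\sim\sqrt{3\log n/(2n)}$. It has been conjectured that a fractional decomposition exists as soon as this point is passed~\cite{MS}. There, a typical edge lies in only $\frac32\log n$ triangles, and some edges lie in just one.

This article proves the conjecture, together with its analogue for all cliques in all uniformities, in a form that holds along the whole random process. The emphasis on degree concentration comes from a different subject, namely, the analysis of partially observed diffusion networks by Matta, Santos and Sayed~\cite{MSS}.

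\section{Overview of the Decomposition Problem}
\label{sec:overview}
Fix integers $r>k\geq 2$ and let $s\dfz\binom rk$. Let $G$ be a $k$-uniform hypergraph ($k$-graph) with edge set $E$. A {\em clique} is a set of $r$ vertices whose $s$ subsets of size $k$ are all edges. Given weights $x_T\geq0$ on the cliques, the {\em load} of an edge $e$ is
\beq
\ell(e)\dfz\sum_{T\supset e}x_T .
\eeq
The weights form a {\em fractional decomposition} if every load equals one.

Loads close to one are easy to obtain. The difficulty is to cancel the remaining error without making any weight negative, which calls for a bound on every single correction. For a function $y$ on the edges, write $y(T)\dfz\sum_{e\subset T}y_e$. The way in which corrections propagate is described by the operator
\beq
(Ky)(e)\dfz\sum_{T\supset e}\frac{x_T}{\ell(e)}\,y(T)
=y_e+\sum_{T\supset e}\frac{x_T}{\ell(e)}\sum_{h\subset T,\,h\neq e}y_h .
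\label{eq:K}
\eeq
The matrix $K/s$ drives a diffusion over the edges. Equation~(\ref{eq:K}) can also be read as a partial observation: a random clique is seen through one edge $e$, and the result is the desired value $y_e$ plus the influence of the unseen edges.

\subsection{Concentration, Bias and Gap}
In~\cite{MSS}, an estimator of the links among the probed nodes of a random network is likewise written as the desired value plus the influence of the unseen nodes. When the smallest and largest degrees concentrate, that influence is shown to collapse to a common bias. The estimates then cluster at predictable levels separated by a gap, whether the network is sparse or dense. Each of these three ideas has a counterpart here.

\vspace*{4pt}\noindent{\bf {\em Concentration}}.
The relevant degree of an edge is the number of cliques that contain it. At the threshold these degrees do not concentrate uniformly. We restore concentration by setting aside a few cliques and normalizing the weights of the others by the degrees.

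\vspace*{4pt}\noindent{\bf {\em Bias}}.
Up to a small mean-square error, the influence of an unseen edge $h$ on $e$ depends only on the vertices that $h$ and $e$ share. This bias is not small. However, it is positive semidefinite, so there is no need to remove it.

\vspace*{4pt}\noindent{\bf {\em Gap}}.
As a result, the eigenvalues of $K$ cluster near the integers $1,\ldots,s$, with a gap separating them from zero. The inverse of $K$ can then be replaced by a polynomial of fixed degree, and this is what leads to a uniform bound on the corrections.

\vspace*{4pt}
What we borrow from~\cite{MSS} is the emphasis on degree concentration. Its estimates do not apply to $K$, whose entries are dependent, and the clustering takes place here among eigenvalues rather than entries.

\section{Related Work}
The results recalled in this section are given for comparison, and no proof depends on them.\footnote{The statements of the recent preprints~\cite{DKP,MS,JS} are quoted from memory.}

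\subsection{Decompositions of Dense Hypergraphs}
For complete hypergraphs, the counterpart of $K$ belongs to the Johnson scheme and can be inverted explicitly. Dukes~\cite{Dukes} perturbs this inverse in the maximum norm to decompose hypergraphs that are nearly complete. Such a perturbation is not available over sparse random hypergraphs, where $K$ is close to its ideal form only in mean square.

\subsection{Decompositions of Random Hypergraphs}
Delcourt, Kelly and Postle~\cite{DKP} obtain fractional triangle decompositions of $\mathscr{G}(n,p)$ for $p\geq n^{-1/3+o(1)}$, along with results for larger cliques and for integral packings. Mahabaduge and Simkin~\cite{MS} reach $p\geq n^{-4/11+o(1)}$ by repeatedly redistributing the load errors. The closest work known to us is that of Joos and Smith~\cite{JS}, who develop this iteration and reach
\beq
p\geq n^{-\frac{r-k}{s-1}+o(1)}
\label{eq:previous}
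\eeq
for all $r>k\geq2$. The exponent in~(\ref{eq:previous}) is optimal, but the threshold itself is left undetermined. For $k=1$, which is the case of perfect fractional matchings in a random hypergraph, sharp results are due to Krivelevich~\cite{Kriv} and to Devlin and Kahn~\cite{DK}.

\subsection{Main Advances}
{---} We replace the factor $n^{o(1)}$ in~(\ref{eq:previous}) by the exact logarithmic factor and the exact constant, and we find the limiting probability in the critical window, for all $r>k\geq2$.

{---} We show that uncovered edges are the only obstruction at every stage of the random process. This is needed in addition to the threshold because decomposability is not a monotone property.

{---} We allow the admissible cliques to be sampled at random as well. This covers fractional Steiner systems in random $r$-graphs.

{---} We give a deterministic criterion for exact decomposability whose tolerance depends only on $k$ and $r$.

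Several of our tools have known precedents. Lemma~\ref{lem:cov} is a weak form of the converse to the expander mixing lemma of Bilu and Linial~\cite{BL}. Nearly commuting conditional expectations and clustered spectra are familiar from high-dimensional expanders~\cite{KO,GLL}. The change of exponent in Lemma~\ref{lem:l1} is in the spirit of Matou\v{s}ek's extrapolation of Poincar\'e inequalities~\cite{Mat}. The counting of rooted extensions follows Spencer~\cite{Spencer}, and random sampling is used to shorten a union bound, as in the work of Conlon and Gowers~\cite{CG}.

\subsection{Outline}
Section~\ref{sec:model} introduces the random model. Section~\ref{sec:det} states the deterministic criterion, and Sec.~\ref{sec:main} states the threshold results. Section~\ref{sec:examples} gives examples. All proofs are in the appendices.

\vspace*{4pt}
{\em Notation}. Logarithms are natural. Limits refer to $n\to\infty$, and ``with high probability'' means with probability tending to one. Implied constants depend only on $k$ and $r$, unless stated otherwise. For a vertex set $\sigma$, the set of edges containing $\sigma$ is $E_\sigma$. For $0\leq j<k$ we put $\gamma_j\dfz\binom{r-k}{k-j}$. Given $\sigma\subset e\subset T$ with $|\sigma|=j$, this is the number of edges $e'\subset T$ such that $e\cap e'=\sigma$.

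\section{Random Hypergraph Model}
\label{sec:model}
\begin{definition}[Block model]
On $n$ vertices, each $k$-set is an edge with probability $p$, and each $r$-set is {\em active} with probability $\theta$, all independently. A {\em block} is an active clique. The {\em degree} $d_e$ of an edge is the number of blocks containing it, and $e$ is {\em uncovered} if $d_e=0$.~\hfill$\square$
\end{definition}

The choice $\theta=1$ gives the usual random $k$-graph, in which every clique is a block. The parameters may depend on $n$. The expected number of edges and the expected degree of an edge are
\beq
\boxed{N\dfz\binom nk p,\qquad D\dfz\binom{n-k}{r-k}p^{s-1}\theta}
\eeq
Two regimes should be distinguished.

--- {\em Uniform concentration regime}. If $D/\log n\to\infty$, all degrees are asymptotic to $D$. This is the counterpart of the regime studied in~\cite{MSS}.

--- {\em Critical regime}. If $D$ is of order $\log n$, degrees deviate from $D$ by constant factors. The last uncovered edges disappear in this regime, at $D\approx\log N$.

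The {\em random $k$-graph process} starts with no edges and adds the $\binom nk$ possible edges one at a time, in uniformly random order.

\section{Exact Decomposition from Concentrated Loads}
\label{sec:det}
This section is deterministic. Given $\sigma$ with $|\sigma|<k$ and sets $A,B\subseteq E_\sigma$, an {\em $(A,B)$-triple} is a triple $(e,e',T)$ with $e\in A$, $e'\in B$, $e\cap e'=\sigma$, and $T$ a clique containing $e\cup e'$. We denote by $x(A,B)$ the sum of $x_T$ over all such triples.

\begin{definition}[Regular weights]
\label{def:regular}
Nonnegative weights $x$ are {\em $\epsilon$-regular} if
\beq
|\ell(e)-1|\leq\epsilon\quad\textnormal{for every edge }e,
\label{eq:R1}
\eeq
and if, for every $\sigma$ with $j=|\sigma|<k$ and $E_\sigma\neq\emptyset$, and all $A,B\subseteq E_\sigma$,
\beq
x(A,B)\leq\gamma_j\frac{|A|\,|B|}{|E_\sigma|}+\epsilon\,(|A|+|B|).
\label{eq:R2}
\eeq
~\hfill$\square$
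\end{definition}

\begin{theorem}[Regular weights can be made exact]
\label{th:det}
There exist $\epsilon_0>0$ and $C$, depending only on $k$ and $r$, with the following property. If a $k$-graph has $\epsilon$-regular weights $x$ with $0<\epsilon\leq\epsilon_0$, then it has a fractional decomposition $x'$ such that
\beq
\boxed{|x'_T-x_T|\leq C\epsilon\,x_T\quad\textnormal{for every clique }T}
\eeq
\end{theorem}
\begin{IEEEproof}
See Appendices~\ref{app:gap} and~\ref{app:det}.
\end{IEEEproof}

\begin{remark}[Role of concentration]
The tolerance $\epsilon_0$ does not depend on the number of vertices or on the density. Errors of a small constant size in the loads are therefore acceptable. This is essential in the critical regime, where no polynomially small error is available to start from.~\hfill$\square$
\end{remark}

\begin{remark}[Bias]
Condition~(\ref{eq:R2}) says that two edges of a random clique are nearly independent once their common vertices are given. It does not ask that they be nearly independent outright, which would fail for intersecting edges. The dependence through the common vertices is the bias described in Sec.~\ref{sec:overview}.~\hfill$\square$
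\end{remark}

\section{Achievability of the Covering Threshold}
\label{sec:main}
\begin{theorem}[Decomposition of the covered edges]
\label{th:block}
In the block model, assume that
\beq
D\geq\max\left\{1,\tfrac23\log N\right\}.
\label{eq:range}
\eeq
Then, with high probability, the blocks can be given nonnegative weights such that every edge that lies in a block has load one.
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:block}. The degrees are studied in Appendix~\ref{app:degrees}, and the estimate behind~(\ref{eq:R2}) is proved in Appendix~\ref{app:mixing}.
\end{IEEEproof}

\begin{theorem}[Uncovered edges are the only obstruction]
\label{th:process}
Fix $r>k\geq2$. With high probability, every $k$-graph $G$ that occurs in the random $k$-graph process satisfies
\beq
\boxed{G\textnormal{ has a fractional decomposition}\iff\textnormal{every edge of }G\textnormal{ lies in a clique}}
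\eeq
\end{theorem}
\begin{IEEEproof}
See Appendix~\ref{app:process}.
\end{IEEEproof}

\begin{corollary}[Critical window]
\label{cor:window}
In the block model, assume that $N\to\infty$ and $D-\log N\to\tau\in[-\infty,+\infty]$. Then
\beq
\boxed{\P[\,G\textnormal{ has a fractional decomposition into blocks}\,]\longrightarrow\exp(-e^{-\tau})}
\eeq
\end{corollary}
\begin{IEEEproof}
See Appendix~\ref{app:process}.
\end{IEEEproof}

Solving $D=\log N$ with $\theta=1$ gives the sharp threshold
\beq
p^\star=\left[(r-k)!\left(k-\frac{r-k}{s-1}\right)\frac{\log n}{n^{r-k}}\right]^{1/(s-1)}.
\eeq
For any fixed $\epsilon>0$, a fractional decomposition exists with high probability if $p\geq(1+\epsilon)p^\star$. With high probability none exists if $p\leq(1-\epsilon)p^\star$ and $N\to\infty$. The last proviso only excludes the empty hypergraph.

\section{Illustrative Examples}
\label{sec:examples}
{\em Triangles}. For $k=2$ and $r=3$ we have $p^\star=\sqrt{3\log n/(2n)}$. More precisely, if
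\beq
np^2=\tfrac32\log n+\tfrac12\log\log n+\tfrac12\log\tfrac38+\tau,
\eeq
then $\mathscr{G}(n,p)$ has a fractional triangle decomposition with probability tending to $\exp(-e^{-\tau})$.

{\em Larger cliques}. For $k=2$ and $r=4$ we have $p^\star=\left(16\log n/(5n^2)\right)^{1/5}$.

{\em Steiner systems}. When $p=1$, the blocks form a random $r$-graph, and a decomposition into blocks is a fractional Steiner system. For triples, if $\theta=(2\log n-\log2+\tau)/n$, then a fractional Steiner triple system exists with probability tending to $\exp(-e^{-\tau})$.

{\em Concentration alone is not enough}. In the complete tripartite graph with parts of sizes $m,m,m+1$, the weights $x_T=1/m$ give loads $1+O(1/m)$. There is no fractional decomposition, since each triangle uses one edge from each of three classes, and the classes have unequal sizes. Thus~(\ref{eq:R2}) cannot be dropped from Theorem~\ref{th:det}.

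\section{Concluding Remarks and Open Issues}
We have shown that a random hypergraph is fractionally decomposable into cliques exactly when its edges are covered by cliques. The property that drives the proof is the concentration of suitably weighted degrees, which yields a gap for the operator $K$ at every density above the threshold.

Our results concern fractional decompositions only. Yuster's conjecture~\cite{Yuster} that integral triangle packings leave only $O(n)$ edges at comparable densities is not settled here. Another open issue is how far~(\ref{eq:range}) can be relaxed. We use it to keep edges of very low degree far apart, and for much smaller $D$ one would have to deal with clusters of such edges.

\appendices

\section{Emergence of the Gap}
\label{app:gap}
\begin{lemma}[From sets to functions]
\label{lem:cov}
Let $(e,e')$ be a pair of random elements of a finite set, with joint law $\nu$ and common marginal $\pi$. Let $0<\epsilon\leq1$, and assume that $\nu(A\times B)\leq\pi(A)\pi(B)+\epsilon(\pi(A)+\pi(B))$ for all $A,B$. Then, for all real functions $f,g$,
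\beq
|\mathrm{Cov}(f(e),g(e'))|\leq5\,\epsilon^{1/4}\|f\|_{L^2(\pi)}\|g\|_{L^2(\pi)}.
\eeq
\end{lemma}
\begin{IEEEproof}
Let $\Phi(A,B)=\nu(A\times B)-\pi(A)\pi(B)$. We have $-\Phi(A,B)=\Phi(A,B^c)\leq2\epsilon$, and also $-\Phi(A,B)\leq(\pi(A)+\pi(B))^2$. Taking the geometric mean of these bounds and setting $\epsilon_1=\sqrt{2\epsilon}$, we get
\beq
|\Phi(A,B)|\leq\min\left\{\pi(A),\ \pi(B),\ \epsilon_1(\pi(A)+\pi(B))\right\}.
\eeq
Suppose first that $f,g\geq0$ have unit norm. Their covariance is
\[
\int_0^\infty\!\!\int_0^\infty\Phi(\{f>a\},\{g>b\})\,da\,db .
\]
Let $L=\epsilon_1^{-1/2}$. The region $b<a/L$ contributes at most $\int(a/L)\,\pi(f>a)\,da=1/(2L)$ in absolute value, and so does the region $a<b/L$. The rest contributes at most
\[
\epsilon_1\int La\,\pi(f>a)\,da+\epsilon_1\int Lb\,\pi(g>b)\,db=\epsilon_1L .
\]
The total is $2\sqrt{\epsilon_1}$. Splitting general $f,g$ into positive and negative parts costs a factor $2$, and $4(2\epsilon)^{1/4}\leq5\epsilon^{1/4}$.
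\end{IEEEproof}

From now until the end of Appendix~\ref{app:det}, $x$ is $\epsilon$-regular with $\epsilon$ sufficiently small, and $E\neq\emptyset$. Choose a clique with probability proportional to $x_T$, and list its vertices in uniformly random order as $\omega=(\omega_1,\ldots,\omega_r)$. For $I\subseteq\{1,\ldots,r\}$, let $P_I$ be the conditional expectation given $\omega_I=(\omega_i)_{i\in I}$. If $|I|=k$, the edge formed by $\omega_I$ has law $\pi(e)\propto\ell(e)$.

Norms of functions on edges refer to $\pi$, and norms of functions of $\omega$ refer to the law of $\omega$. Define
\beq
(Uy)(\omega)\dfz\sum_{|I|=k}y(\omega_I),\qquad S\dfz\sum_{|I|=k}P_I,
\eeq
where $y(\omega_I)$ is the value of $y$ on the edge formed by $\omega_I$. Since $Uy$ does not depend on the ordering, (\ref{eq:K}) says that $(Ky)(\omega_I)=(P_IUy)(\omega)$ whenever $|I|=k$. It follows that $K$ is self-adjoint, and that for all $q\geq1$,
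\beq
UK=SU,\qquad\langle y,Ky\rangle=\frac{\|Uy\|_2^2}{s},\qquad\|Ky\|_q\leq\|Uy\|_q\leq s\|y\|_q .
\label{eq:basic}
\eeq

\begin{lemma}[Clustering of the eigenvalues]
\label{lem:cluster}
Let $\delta=\epsilon^{1/4}$. Every eigenvalue $\lambda$ of $K$ satisfies
\beq
\lambda\geq1-O(\delta),\qquad\prod_{i=1}^s\left|1-\frac\lambda i\right|=O(\delta).
\eeq
\end{lemma}
\begin{IEEEproof}
We first show that, for distinct $k$-sets $I$ and $J$,
\beq
\|P_IP_J-P_{I\cap J}\|_{2\to2}=O(\delta).
\label{eq:bias}
\eeq
Condition on $\omega_{I\cap J}$. Let $\sigma$ be its set of vertices, $j=|\sigma|$, and $\ell(A)=\sum_{e\in A}\ell(e)$. Note that $\gamma_j\geq1$. The edges formed by $\omega_I$ and $\omega_J$ have joint law and marginals
\[
\nu_\sigma(A\times B)=\frac{x(A,B)}{\gamma_j\,\ell(E_\sigma)},\qquad\pi_\sigma(A)=\frac{\ell(A)}{\ell(E_\sigma)} .
\]
By~(\ref{eq:R1}) and~(\ref{eq:R2}), the hypothesis of Lemma~\ref{lem:cov} holds with $O(\epsilon)$ in place of $\epsilon$. For any functions $F,H$ of $\omega$,
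\[
\langle F,(P_IP_J-P_{I\cap J})H\rangle=\E\left[\mathrm{Cov}(P_IF,P_JH\mid\omega_{I\cap J})\right].
\]
Given the two edges, the orderings of $\omega_{I\setminus J}$ and $\omega_{J\setminus I}$ are independent and uniform. Averaging $P_IF$ and $P_JH$ over these orderings preserves the conditional covariance and does not increase the norms. Lemma~\ref{lem:cov} and the Cauchy--Schwarz inequality now give~(\ref{eq:bias}).

Write $y_I=y(\omega_I)$. By symmetry $P_{I\cap J}\,y_I=P_{I\cap J}\,y_J$. Hence, for $I\neq J$, (\ref{eq:bias}) gives
\beq
\langle y_I,y_J\rangle=\langle y_I,P_IP_J\,y_J\rangle\geq\|P_{I\cap J}\,y_I\|_2^2-O(\delta)\|y\|_2^2 .
\eeq
The first term on the right is the bias, and it is nonnegative. Summing over $I$ and $J$ yields $\|Uy\|_2^2\geq(s-O(\delta))\|y\|_2^2$. By~(\ref{eq:basic}), this proves the first claim.

Taking adjoints in~(\ref{eq:bias}) shows that the $s$ projections $P_I$ commute up to $O(\delta)$. Expand $S(S-1)\cdots(S-s)$ as a combination of words in the $P_I$. Sort each word into a fixed order, at a cost $O(\delta)$, and use $P_I^2=P_I$. What remains is the multilinear reduction of $\prod_{i=0}^s(u_1+\cdots+u_s-i)$, evaluated at the projections. This polynomial vanishes on $\{0,1\}^s$, so its multilinear reduction is zero. Therefore
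\[
\|S(S-1)\cdots(S-s)\|_{2\to2}=O(\delta).
\]
If $Ky=\lambda y$ with $y\neq0$, then $Uy\neq0$ and $SUy=\lambda Uy$. Thus $|\lambda(\lambda-1)\cdots(\lambda-s)|=O(\delta)$. Since $\lambda\geq1/2$, the second claim follows.
\end{IEEEproof}

\section{Proof of Theorem~\ref{th:det}}
\label{app:det}
We begin by converting the gap into an $L^1$ inequality, which is dual to the uniform bound that we seek.

\begin{lemma}[Gap in $L^1$]
\label{lem:l1}
If $\epsilon$ is sufficiently small in terms of $k$ and $r$, then every real function $y$ on the edges satisfies
\beq
\boxed{\sum_e\ell(e)\,|y_e|\leq C_2\sum_Tx_T\,|y(T)|}
\label{eq:l1}
\eeq
where $C_2$ depends only on $s$.
\end{lemma}
\begin{IEEEproof}
Define the polynomial $Q$ by $\prod_{i=1}^s(1-t/i)=1-tQ(t)$, and let $R=\mathrm{Id}-Q(K)K$. By~(\ref{eq:basic}), there is $C_1\geq1$, depending only on $s$, that bounds the norms of both $Q(K)$ and $R$ on $L^q$ for {\em every} $q\in[1,2]$. Fix
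\beq
q=1+\frac1{16\,C_1^2s^2}.
\label{eq:q}
\eeq
Lemma~\ref{lem:cluster} gives $\|R\|_{2\to2}=O(\delta)$. By the Riesz--Thorin interpolation theorem,
\[
\|R\|_{q\to q}\leq\|R\|_{1\to1}^{2/q-1}\,\|R\|_{2\to2}^{2-2/q}\leq\tfrac12
\]
once $\epsilon$ is small enough. For any function $z$ on the edges we have $z=Q(K)Kz+Rz$. Using~(\ref{eq:basic}) again,
\beq
\|z\|_q\leq2C_1\|Uz\|_q .
\label{eq:lq}
\eeq

Now let $\psi(a)=\mathrm{sgn}(a)|a|^{1/q}$. For $0<a\leq1$,
\[
0\leq a^{1/q}-a\leq(1-1/q)\,a^{1/q}\log(1/a)\leq q-1 .
\]
Thus, if $\sum_{i=1}^s|a_i|=1$, then $|\sum_i\psi(a_i)|\leq|\sum_ia_i|+s(q-1)$. Both terms on the right are at most one. Raising to the power $q\leq2$ and using homogeneity, we obtain for all real $a_1,\ldots,a_s$:
\beq
\Big|\sum_i\psi(a_i)\Big|^q\leq2\Big|\sum_ia_i\Big|+2s(q-1)\sum_i|a_i| .
\label{eq:mazur}
\eeq
Apply~(\ref{eq:lq}) to $z=\psi(y)$, and then use~(\ref{eq:mazur}) and~(\ref{eq:q}):
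\[
\|y\|_1=\|z\|_q^q\leq4C_1^2\left(2\|Uy\|_1+2s^2(q-1)\|y\|_1\right)=8C_1^2\|Uy\|_1+\tfrac12\|y\|_1 .
\]
Hence $\|y\|_1\leq16C_1^2\|Uy\|_1$. Since $\sum_e\ell(e)=s\sum_Tx_T$, this is~(\ref{eq:l1}) with $C_2=16sC_1^2$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:det}]
By~(\ref{eq:R1}) and~(\ref{eq:l1}), every $y$ satisfies
\[
\Big|\sum_e(1-\ell(e))\,y_e\Big|\leq2C_2\,\epsilon\sum_Tx_T|y(T)| .
\]
The sum on the left therefore defines a linear functional of norm at most $2C_2\epsilon$ on the subspace of $L^1(x)$ formed by the functions $T\mapsto y(T)$. By the Hahn--Banach theorem, there are numbers $u_T$ with $|u_T|\leq2C_2\epsilon$ such that
\[
\sum_Tx_Tu_T\,y(T)=\sum_e(1-\ell(e))\,y_e\quad\textnormal{for all }y.
\]
Taking for $y$ the indicator of an edge shows that the weights $x'_T=x_T(1+u_T)$ give load one to that edge. They are nonnegative if $2C_2\epsilon_0\leq1$.
\end{IEEEproof}

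\section{Useful Properties of the Degrees}
\label{app:degrees}
We use two standard inequalities~\cite[Th.~2.14 and Lemma~2.46]{JLR}. Consider independent Bernoulli variables and a finite family of events, each stating that all variables in some given set equal one. Let $Y$ be the number of events that occur, with mean $\mu$. Let $Y_0$ be the largest number of occurring events whose sets of variables are pairwise disjoint. Let $\Delta$ be the sum of the joint probabilities over ordered pairs of distinct events that share a variable. With $\varphi(a)=(1+a)\log(1+a)-a$ and $\varphi(-1)=1$,
\begin{align}
\P[Y\leq(1-a)\mu]&\leq\exp\left(-\varphi(-a)\,\frac{\mu^2}{\mu+\Delta}\right),&&0\leq a\leq1,
\label{eq:lower}\\
\P[Y_0\geq\bar\mu+u]&\leq e^{-\bar\mu\,\varphi(u/\bar\mu)}\leq\left(1+\frac u{\bar\mu}\right)^{-u/2},&&\bar\mu\geq\mu,\ u>0 .
\label{eq:upper}
\end{align}
Inequality~(\ref{eq:upper}) is stated in~\cite{JLR} for $\bar\mu=\mu$. The general case follows because, for a fixed value of $\bar\mu+u$, the exponential bound increases with $\bar\mu$.

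In Appendices~\ref{app:degrees} and~\ref{app:mixing} we assume~(\ref{eq:range}), together with
\beq
D\leq\log^2n .
\label{eq:cap}
\eeq
Since $s-1\geq k(r-k)$ and $D\geq1$, we have $p=\Omega(n^{-1/k})$. In particular, $N\geq n$ and $D\geq\frac23\log n$ for large $n$. An event is {\em overwhelming} if it fails with probability $O(n^{-5k})$, uniformly over such $p$ and $\theta$. In these two appendices, implied constants may also depend on the fixed parameters $w$, $m$ and $\eta$.

Condition~(\ref{eq:cap}) alone implies that, for some $c>0$ and large $n$,
\beq
p\theta\leq n^{-c},\qquad n^{r-j}p^{\,s-\binom jk}\theta\leq n^{-c}\quad\textnormal{for }k<j<r .
\label{eq:balanced}
\eeq
Indeed, for $0<\alpha\leq1$ we have $p^{\alpha(s-1)}\theta\leq(p^{s-1}\theta)^\alpha\leq n^{-\alpha(r-k)+o(1)}$. The first bound is the case $\alpha=1/(s-1)$. For the second, take $\alpha=(s-\binom jk)/(s-1)$. This exceeds $(r-j)/(r-k)$ by the strict convexity of $j\mapsto\binom jk$ for $j\geq k$.

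Let $W$ be a vertex set of size at most $w$. An {\em extension over $W$} with {\em root} $e$ is an active $r$-set $T$ such that $T\cap W=e$ has size $k$ and all $k$-subsets of $T$ other than $e$ are edges. If its root is an edge, an extension is a block. Extensions are independent of all edges and activity variables inside $W$. Two distinct extensions {\em overlap} if they share a vertex outside $W$. Extensions that do not overlap involve disjoint variables.

The number $Y$ of extensions with root among $m$ given $k$-subsets of $W$ satisfies
\beq
\mu=mD\,(1-O(1/n)),\qquad\Delta\leq\E[\textnormal{number of ordered overlapping pairs}]\leq n^{-c/2}.
\label{eq:muDelta}
\eeq
To check the last bound, consider a pair $T,T'$ sharing $i\geq1$ vertices outside $W$. The sum over $T$ contributes $O(D)$. If $i<r-k$, the sum over $T'$ contributes $O(n^{-c})$, by~(\ref{eq:balanced}) with $j=k+i$. If $i=r-k$, the roots differ and there are $O(1)$ choices of $T'$. Then $T'$ must be active, and it needs an edge containing both a vertex of its root that is not in $T$ and a vertex outside $W$. This costs a factor $p\theta\leq n^{-c}$.

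\begin{lemma}[Few overlaps]
\label{lem:overlap}
For fixed $w$, the following events are overwhelming.
\begin{enumerate}
\item[(a)] Every set of $k+1$ vertices lies in $O(1)$ blocks.
\item[(b)] For every $W$ with $|W|\leq w$, among the blocks that are extensions over $W$, only $O(1)$ overlap another one.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
(a) Fix $m\geq2$. By the sunflower lemma~\cite{ER}, any sufficiently large constant number of $r$-sets includes $m$ whose pairwise intersections all coincide. For blocks through a common $(k+1)$-set, this intersection has size $j$ with $k<j<r$. By~(\ref{eq:balanced}), the expected number of such configurations is $O(n^{r-cm})$. It suffices to take $m$ large.

(b) By~(\ref{eq:muDelta}), the probability that some $W$ has $m$ overlapping pairs whose unions are disjoint outside $W$ is $O(n^{w-cm/2})$. Take $m$ large, and choose a maximal collection of such pairs. We obtain $O(1)$ vertices outside $W$ that meet the union of every overlapping pair. By~(a), each vertex outside $W$ lies in $O(1)$ blocks that are extensions over $W$. Thus $O(1)$ such blocks contain one of the chosen vertices, and $O(1)$ others overlap them.
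\end{IEEEproof}

Fix $0<\eta\leq1/4$, and call an edge {\em irregular} if $|d_e-D|>\eta D$. For $j<k$, let $M_j\dfz\binom{n-j}{k-j}p$, and note that $M_j=\Omega(\sqrt n)$.

\begin{lemma}[Local concentration]
\label{lem:degrees}
The following events are overwhelming.
\begin{enumerate}
\item[(a)] Every edge has degree $O(D)$.
\item[(b)] Every edge $e$ lies in $O(1)$ blocks that contain an irregular edge other than $e$.
\item[(c)] $|E_\sigma|\leq(1+o(1))M_j$ for every $\sigma$ with $|\sigma|=j<k$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Part~(c) is the Chernoff bound. For the other parts, we work on the events of Lemma~\ref{lem:overlap}. With $W=e$ they give $d_e\leq Y_0+O(1)$. Part~(a) then follows from~(\ref{eq:upper}), with $u$ a large multiple of $D$, and a union bound.

For~(b), let $m$ be a large constant, and take $w=mr$ in Lemma~\ref{lem:overlap}. After discarding $O(1)$ blocks, those containing $e$ are disjoint outside $e$. Suppose that $2m$ of these contain an irregular edge other than $e$. Then there are blocks $T_1,\ldots,T_m$ through $e$, disjoint outside $e$, and edges $h_i\subset T_i$ with $h_i\neq e$, whose degrees all deviate in the same direction. The $h_i$ are distinct. The expected number of configurations $(e,T_i,h_i)_{i\leq m}$, with no condition on degrees, is at most $N(sD)^m$.

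Let $W=\bigcup_iT_i$, and consider the extensions over $W$ with roots $h_1,\ldots,h_m$. They are independent of the presence of the configuration. Lemma~\ref{lem:overlap} gives
\[
Y\leq\sum_id_{h_i}\leq Y+O(1)\leq Y_0+O(1).
\]
Hence either $Y\leq(1-\eta/2)\mu$ or $Y_0\geq(1+\eta/2)\mu$. By~(\ref{eq:lower}), (\ref{eq:upper}) and~(\ref{eq:muDelta}), each alternative has probability at most $e^{-\eta^2mD/20}$. Finally, $2N(sD)^me^{-\eta^2mD/20}=O(n^{-5k})$ for large $m$, because $D\geq\frac23\log n$.
\end{IEEEproof}

Call an edge {\em deficient} if $d_e<D/100$. Two edges are {\em linked} if there is a sequence of at most four blocks, consecutive ones sharing an edge, whose first block contains one of them and whose last block contains the other.

\begin{lemma}[Deficient edges are far apart]
\label{lem:far}
The probability that two distinct deficient edges are linked is
\beq
O\left(ND^4e^{-1.8D}\right)=O\left(D^4e^{-0.3D}\right).
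\eeq
\end{lemma}
\begin{IEEEproof}
We may assume that the blocks of the sequence are distinct. The expected number of choices of the first block is $O(ND)$. Each later block shares at least $k$ vertices with the earlier ones, so by~(\ref{eq:balanced}) it contributes a factor $O(D)$. The expected number of sequences, with two marked edges $e\neq e'$, is thus $O(ND^4)$.

Let $W$ be the union of the blocks, and let $Y$ count the extensions over $W$ with root $e$ or $e'$. If both edges are deficient, then $Y\leq\mu/50$. This event is independent of the presence of the sequence. Since $\varphi(-0.98)>0.9$, it follows from~(\ref{eq:lower}) and~(\ref{eq:muDelta}) that, for large $n$,
\beq
\P[Y\leq\mu/50]\leq e^{-1.8D}.
\label{eq:twolow}
\eeq
Finally, $N\leq e^{1.5D}$ by~(\ref{eq:range}).
\end{IEEEproof}

\section{Useful Mixing Estimate}
\label{app:mixing}
Let $t(A,B)$ be the number of $(A,B)$-triples $(e,e',T)$ in which $T$ is a block.

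\begin{lemma}[Near independence of two edges of a block]
\label{lem:mixing}
For fixed $\eta$, the following event is overwhelming. For every $\sigma$ with $|\sigma|=j<k$ and all $A,B\subseteq E_\sigma$,
\beq
\boxed{t(A,B)\leq\gamma_jD\,\frac{|A|\,|B|}{M_j}+\eta D\,(|A|+|B|)}
\label{eq:mixing}
\eeq
\end{lemma}
\begin{IEEEproof}
If $\gamma_j=0$ there are no triples, so let $\gamma_j\geq1$. We work on the events of Lemmas~\ref{lem:overlap} and~\ref{lem:degrees}, and we suppose that $A,B$ violate~(\ref{eq:mixing}). The first step extracts a violation involving independent events. The second step shows that such a violation is very unlikely.

{\em Step 1: sampling}. We have $t(A,B)=O(D|A|)$ by Lemma~\ref{lem:degrees}(a), and $t(A,B)=O(|A||B|)$ by Lemma~\ref{lem:overlap}(a). The latter bound forces $|A|,|B|=\Omega(D)$. Discard the triples for which $e\cup e'$ lies in more than one block. By Lemma~\ref{lem:overlap}(b) with $W=e$, there are $O(|A|)$ of them.

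Let $\rho=D^{-2/3}$. Choose $A'\subseteq A$ and $B'\subseteq B$ independently and uniformly, with sizes $\lceil\rho|A|\rceil$ and $\lceil\rho|B|\rceil$. These sizes are asymptotic to $\rho|A|$ and $\rho|B|$. A triple $(e,e',T)$ {\em survives} if $e\in A'$ and $e'\in B'$, which happens with probability at least $\rho^2$. Call the other $s-2$ edges of $T$ its {\em free} edges. A surviving triple is {\em isolated} if:
\begin{enumerate}
\item[i)] no edge of $T$ other than $e$ is in $A'$, and no edge of $T$ other than $e'$ is in $B'$;
\item[ii)] no surviving triple $(f,f',T')$ with $T'\neq T$ contains a free edge of $T$.
\end{enumerate}
Given survival, i) fails with probability $O(\rho)$. There are $O(D)$ triples that could violate ii). None of them has $(f,f')=(e,e')$, because of the discarding. By Lemma~\ref{lem:overlap}(a), only $O(1)$ have $f=e$ or $f'=e'$, and each of these survives with conditional probability $O(\rho)$. Each of the others survives with conditional probability $O(\rho^2)$. Hence a surviving triple is isolated with probability $1-O(\rho+\rho^2D)=1-o(1)$.

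Some choice of $A',B'$ therefore has at least $\rho^2\,t(A,B)-o(\rho^2D|A|)$ isolated triples. Their blocks are distinct, and their sets of free edges are pairwise disjoint and avoid $A'\cup B'$. Put $a=|A'|+|B'|$ and
\[
\bar\mu\dfz|A'||B'|\binom{n-2k+j}{r-2k+j}p^{s-2}\theta=(1+o(1))\,\rho^2\gamma_jD\,\frac{|A||B|}{M_j},\qquad u\dfz\frac{\eta\rho Da}2 .
\]
Since $|A|,|B|\leq(1+o(1))M_j$, we have $a\leq3\rho M_j$. For the same reason, the violation of~(\ref{eq:mixing}) implies that there are at least $\bar\mu+u$ isolated triples.

{\em Step 2: union bound}. Fix $\sigma$, and fix nonempty families $A',B'$ of $k$-sets containing $\sigma$, with $a=|A'|+|B'|\leq3\rho M_j$. All their members are edges with probability $p^{|A'\cup B'|}$.

Consider the potential triples on $A',B'$ whose free $k$-sets avoid $A'\cup B'$. For each of them, consider the event that $T$ is active and its free $k$-sets are edges. These events are independent of the status of $A'\cup B'$, and their probabilities add up to at most $\bar\mu$. Let $z=\rho M_j/a\geq1/3$. Since $\bar\mu=O(Da^2/M_j)$, we have $u/\bar\mu\geq c'z$ for a constant $c'>0$. By~(\ref{eq:upper}), the probability that at least $\bar\mu+u$ of the events occur on disjoint variables is at most $(1+c'z)^{-\eta\rho Da/4}$.

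For given $\sigma$ and $a$, the sum of $p^{|A'\cup B'|}$ over all choices of $A',B'$ is at most
\[
3^a\sum_{i\leq a}\frac{M_j^i}{i!}\leq\left(\frac{6eM_j}a\right)^a=\left(\frac{6ez}\rho\right)^a .
\]
Uniformly in $z\geq1/3$, we have $\log(6ez/\rho)=O(\log D)\log(1+c'z)$, whereas $\rho D=D^{1/3}$. The total probability for given $\sigma$ and $a$ is therefore at most
\[
(1+c'z)^{-\eta D^{1/3}a/8}\leq(1+c'\rho M_j)^{-\eta D^{1/3}/8},
\]
where we used $(1+v/a)^a\geq1+v$. Since $\rho M_j\geq n^{1/3}$ and $D\to\infty$, this is smaller than any fixed power of $1/n$. There are $O(n^{2k})$ choices of $\sigma$ and $a$, which completes the proof.
\end{IEEEproof}

\section{Proof of Theorem~\ref{th:block}}
\label{app:block}
Assume first that~(\ref{eq:cap}) holds, and let $\eta$ be small in terms of $k$ and $r$. Suppose that the events of Lemmas~\ref{lem:overlap}, \ref{lem:degrees} and~\ref{lem:mixing} hold, and that no two deficient edges are linked. By Lemma~\ref{lem:far}, all this happens with high probability. The rest of the construction is deterministic.

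{\em Removing the deficient edges}. For each deficient edge $e$ with $d_e\geq1$, choose a block $T_e\supset e$ and give it weight one. The chosen blocks are edge-disjoint, since deficient edges are not linked. Delete their edges and the uncovered edges. Delete also every block that contains a deleted edge. Let $E'$ be the set of remaining edges, and let $d'_f$ denote the new degrees.

If $f\in E'$ lost blocks to both $T_e$ and $T_{e'}$, with $e\neq e'$, then $e$ and $e'$ would be linked. Hence $f$ loses blocks to at most one $T_e$. By Lemma~\ref{lem:overlap}(a), $d'_f=d_f-O(1)$. Since $f$ is not deficient, $d'_f\geq D/200$.

{\em Restoring concentration}. Give each remaining block the weight
\beq
\boxed{x_T=\frac1D\prod_{h\subset T}\frac D{d'_h}}
\eeq
and give weight zero to all other cliques of $E'$. Every factor $D/d'_h$ is at most $200$, and it equals $1+O(\eta)+o(1)$ unless $h$ is irregular. Here and below, the constant in $O(\eta)$ depends only on $k$ and $r$. By Lemma~\ref{lem:degrees}(b), every $e\in E'$, irregular or not, has load
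\[
\ell(e)=\frac1{d'_e}\sum_{T\supset e}\ \prod_{h\subset T,\,h\neq e}\frac D{d'_h}=1+O(\eta)+o(1),
\]
where the sum runs over the remaining blocks.

{\em Checking~(\ref{eq:R2})}. Let $A,B\subseteq E'_\sigma$, and consider a triple $(e,e',T)$ whose block contains an irregular edge. That edge differs from at least one of $e$ and $e'$. By Lemma~\ref{lem:degrees}(b), there are $O(|A|+|B|)$ such triples, and each has weight $O(1/D)$. Every other triple has weight at most $(1+O(\eta)+o(1))/D$.

We now apply Lemma~\ref{lem:mixing}, together with $|B|\leq|E'_\sigma|\leq(1+o(1))M_j$, to get
\[
x(A,B)\leq\gamma_j\frac{|A||B|}{|E'_\sigma|}+(O(\eta)+o(1))(|A|+|B|).
\]
For small $\eta$ and large $n$, the weights are thus $\epsilon_0$-regular on $E'$. Theorem~\ref{th:det} gives a fractional decomposition of $E'$ supported on the remaining blocks. Together with the blocks $T_e$, it gives load one to every covered edge.

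Finally, if $D>\log^2n$, retain each active set independently, with the probability that makes the new expected degree equal to $\log^2n$. Condition~(\ref{eq:range}) still holds. By~(\ref{eq:lower}) and~(\ref{eq:muDelta}), the probability that some edge is then uncovered is $O(Ne^{-\log^2n})=O(n^{-5k})$. The case already treated therefore decomposes all the edges.\hfill$\blacksquare$

\section{Proofs of Theorem~\ref{th:process} and Corollary~\ref{cor:window}}
\label{app:process}
We first record two estimates that need only~(\ref{eq:cap}). For any fixed number $m$ of distinct $k$-sets with union $W$, applying~(\ref{eq:lower}) with $a=1$ and~(\ref{eq:muDelta}) gives
\beq
\P[\textnormal{none of them is the root of an extension over }W]\leq e^{-mD+o(1)}.
\label{eq:uncovup}
\eeq
Harris' inequality states that decreasing events of independent variables are positively correlated. For a single $k$-set $e$, it gives
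\beq
\P[\textnormal{there is no extension over }e]\geq(1-p^{s-1}\theta)^{\binom{n-k}{r-k}}=e^{-D-o(1)}.
\label{eq:uncovlow}
\eeq

\begin{IEEEproof}[Proof of Corollary~\ref{cor:window}]
Let $X$ be the number of uncovered edges. If $X>0$, there is no decomposition into blocks. If $\tau>-\infty$, then~(\ref{eq:range}) holds for large $n$, and Theorem~\ref{th:block} gives the converse with high probability. It remains to compute the limit of $\P[X=0]$.

If $\tau=+\infty$, then $\E X\to0$. This follows from~(\ref{eq:uncovup}), after thinning the active sets if $D>\log^2n$.

If $\tau=-\infty$, then~(\ref{eq:uncovup}) and~(\ref{eq:uncovlow}) give $\E X\to\infty$ and $\E[X(X-1)]\leq(1+o(1))(\E X)^2$. Hence $X>0$ with high probability.

If $\tau$ is finite, (\ref{eq:uncovup}) bounds the $m$-th factorial moment of $X$ by $e^{-m\tau}+o(1)$. For the reverse bound, condition on $m$ pairwise disjoint $k$-sets being edges. Such choices form a fraction $1-o(1)$ of all choices. The expected number of blocks containing one of these edges is at most $mD+O(D/N)=mD+o(1)$, where the second term accounts for blocks containing at least two of them. By Harris' inequality, all $m$ edges are uncovered with probability at least $e^{-mD-o(1)}$. Thus $X$ converges in law to a Poisson variable with mean $e^{-\tau}$.
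\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{th:process}]
Give the $k$-sets independent uniform labels in $[0,1]$, and let $G_p$ consist of those with label at most $p$. As $p$ increases, $G_p$ runs through the process. Write $N(p)$ and $D(p)$ for the parameters with $\theta=1$. Let $p_0$ be the solution of $D(p_0)=\frac23\log N(p_0)$ with $D(p_0)\geq1$. Then~(\ref{eq:range}) holds for all $p\geq p_0$. One implication in the theorem is trivial, and we prove the other.

{\em The range $p\leq p_0$}. We show that every nonempty $G_p$ has an uncovered edge. Let $p_1=p_0N(p_0)^{-1/4}$. The first edge of the process lies in a clique of $G_{p_1}$ with probability at most $D(p_1)=o(1)$. This settles $p\leq p_1$.

Next, count the edges of $G_{p_1}$ that lie in no clique of $G_{p_0}$. By~(\ref{eq:uncovup}) and~(\ref{eq:uncovlow}), this count has mean $(1+o(1))N(p_0)^{1/12}$, and its second factorial moment is at most $(1+o(1))$ times the square of the mean. It is therefore positive with high probability, which settles $p_1\leq p\leq p_0$.

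{\em The range $p\geq p_0$}. Cover $[p_0,1]$ by a grid of mesh at most $n^{-3k}$, with $O(n^{3k})$ points including both endpoints. With high probability, no cell contains two labels, so every $G_p$ in this range coincides with the $k$-graph at a grid point.

At each grid point, choose active sets with probability $\theta=\min\{1,\log^2n/D(p)\}$. By a union bound, with high probability all the overwhelming events used in Appendix~\ref{app:block} hold at all grid points. These include the absence of uncovered edges when $\theta<1$. By Lemma~\ref{lem:far}, they also include the absence of linked deficient edges when $D(p)\geq20k\log n$.

It remains to exclude linked deficient edges when $D(p)<20k\log n$, in which case $\theta=1$. Cover this part of the range by $O(1)$ intervals $[p',p'']$ with $p'\geq p_0$ and $D(p'')\leq1.5\,D(p')$. Suppose that two deficient edges are linked in some $G_p$ with $p\in[p',p'']$. Then the linking sequence is present in $G_{p''}$. Moreover, the two edges have at most $0.03\,D(p')$ extensions in $G_{p'}$ over the union of its blocks. These two events involve disjoint sets of labels. By the count in Lemma~\ref{lem:far} and by~(\ref{eq:twolow}), the probability of this occurrence is
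\[
O\left(N(p'')\,D(p'')^4\,e^{-1.8D(p')}\right)=o(1).
\]
With high probability, the construction of Appendix~\ref{app:block} thus succeeds at every grid point. It gives load one to every edge that lies in a clique.
\end{IEEEproof}

\end{document}
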